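\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=3cm,right=3cm,bottom=2cm,top=2cm]{geometry}
\usepackage{hyperref}
\newtheoremstyle{upr}{}{}{}{}{\bfseries}{.}{ }{\thmnumber{#2}.\,\thmname{#1}\thmnote{ (#3)}}
\newtheoremstyle{ita}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmnumber{#2}.\,\thmname{#1}\thmnote{ (#3)}}
\theoremstyle{upr}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{ita}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{definition}
\newtheorem*{thmnonumber}{Theorem}
\newtheorem*{cornonumber}{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wind}{wind}
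\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\db}{\bar\partial}
\newcommand{\En}{\mathcal E}
\newcommand{\Ml}{\underline{\mathcal M}_\delta}
\newcommand{\Mup}{\overline{\mathcal M}_\delta}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\begin{document}
\title{On the exact order of the remainder term of Dirichlet and Neumann counting functions on planar domains with fractal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the weak Weyl--Berry conjecture, together with its converse, for all bounded finitely connected planar domains. For $\delta\in(1,2)$, the Dirichlet counting function stays below the Weyl term by an amount comparable to $t^{\delta/2}$ at \emph{every} large $t$ if and only if the lower and upper inner $\delta$-Minkowski contents of the boundary are positive and finite. For the Neumann Laplacian we obtain the corresponding lower bound on all bounded simply connected domains, and the full equivalence on all quasidisks. No self-similarity is assumed. The main tool is a family of vector-valued test functions which are orthogonal along the boundary, and whose energy is bounded above by the remainder term and below by the geometry.
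\end{abstract}

\section{Introduction}
\paragraph{Historic remarks:}
Let $\Omega\subset\mathbb R^2$ be open and bounded, and let $N_D(\Omega,t)$ and $N_N(\Omega,t)$ count the Dirichlet and Neumann eigenvalues $\le t$ of $-\Delta$. This article is about the remainder terms in Weyl's law,
\[
R_D(\Omega,t):=\frac{\vol_2(\Omega)}{4\pi}t-N_D(\Omega,t),\qquad
R_N(\Omega,t):=N_N(\Omega,t)-\frac{\vol_2(\Omega)}{4\pi}t .
\]
Berry \cite{berry} predicted that a boundary of dimension $\delta\in(1,2)$ produces a remainder of size $t^{\delta/2}$. Brossard and Carmona \cite{BC} showed that $\delta$ has to be the Minkowski dimension, not the Hausdorff dimension. Lapidus \cite{La91} proved that $R_D=\mathcal O(t^{\delta/2})$ if the upper inner Minkowski content $\Mup$ is finite (see Sec.~\ref{sec:mink}), and he made two conjectures. The \emph{modified Weyl--Berry conjecture} asserts that $t^{-\delta/2}R_D$ tends to a universal multiple of the Minkowski content whenever that content exists. The second conjecture only concerns the order of magnitude:
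\begin{equation}\label{eq:weak}
0<\Ml\le\Mup<\infty\quad\Longrightarrow\quad
0<\liminf_{t\to\infty}\frac{R_D(\Omega,t)}{t^{\delta/2}}\le\limsup_{t\to\infty}\frac{R_D(\Omega,t)}{t^{\delta/2}}<\infty .
\end{equation}
Borrowing a term from \cite{CS}, we call \eqref{eq:weak} the \emph{weak Weyl--Berry conjecture}.

For open subsets of the line, Lapidus and Pomerance \cite{LP93} proved both conjectures and the converse of the second. In the plane both fail for general open sets \cite{LP96}, because deleting a countable closed set from a disk changes the Minkowski dimension but not the spectrum. The simply connected case was left open there. Endo \cite{Endo} has recently disproved the modified conjecture for Jordan domains, so that \eqref{eq:weak} is the form of Berry's prediction which remains. It has been verified for special constructions, such as sprays and domains assembled from simple pieces \cite{FV,LV,MV,CS,Endo}. Two-sided bounds for the heat trace hold much more generally \cite{BC}, but they only control averages of $R_D$.

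For Neumann conditions, upper bounds of order $t^{\delta/2}$ are due to Lapidus \cite{La91} for extension domains and to Netrusov and Safarov \cite{NS} for domains bounded by graphs. Kombrink and Schmidt \cite{KS} made such bounds explicit for well-covered domains, which include the Koch snowflake. They deduce from an example in \cite{NS} that the order is attained by some domain in their class. Whether it is attained by the snowflakes themselves is not decided there.

The lower bound in \eqref{eq:weak} is difficult because it fixes the sign of $R_D$ at each large $t$, and this is a case of P\'olya's conjecture (see Rem.~\ref{rem:scope}). Tang and Wang \cite{TW} recently proved that $R_D>0$ on simply connected planar domains, and Baur \cite{Baur} expressed $R_D$ through their boundary monodromy on rectifiable Jordan domains. These statements do not provide a growth rate for $R_D$.

\paragraph{Overview of main results:}
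We prove \eqref{eq:weak} and its converse under a purely topological hypothesis.

\begin{thmnonumber}[Thm.~\ref{thm:wb}]
Let $\delta\in(1,2)$ and let $\Omega\subset\mathbb R^2$ be a bounded finitely connected domain. Then
\[
0<\Ml\le\Mup<\infty\quad\Longleftrightarrow\quad R_D(\Omega,t)\asymp t^{\delta/2}\ \text{ for all large }t .
\]
If $\Omega$ is simply connected, the condition on the left also implies $\liminf_{t\to\infty}t^{-\delta/2}R_N(\Omega,t)>0$. If $\Omega$ is a quasidisk, it is equivalent to $R_N(\Omega,t)\asymp t^{\delta/2}$ for all large $t$.
\end{thmnonumber}

If the inner Minkowski content $\mathcal M$ exists, all limit points of $t^{-\delta/2}R_D$ lie in $[c_\delta\mathcal M,C_\delta\mathcal M]$, where $c_\delta,C_\delta>0$ depend only on $\delta$. Thus the modified conjecture does hold up to a universal factor, and by \cite{Endo} this factor cannot be removed.

\begin{cornonumber}[cf.\ Cor.~\ref{cor:snow}]
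For the Koch snowflake and all homogeneous Rohde snowflakes, both $R_D$ and $R_N$ are comparable to $t^{\delta/2}$ for all large $t$.
\end{cornonumber}

These results come from one inequality, which holds at all energies and assumes nothing about the regularity of the boundary. Write $\Omega_{-\e}:=\{x\in\Omega:\dist(x,\partial\Omega)<\e\}$.

\begin{thmnonumber}[Thm.~\ref{thm:main}]
There is an absolute constant $C_*$ such that, for every bounded simply connected domain $\Omega\subset\mathbb R^2$ and all $t,\e>0$,
\[
\min\{R_D(\Omega,t),R_N(\Omega,t)\}\ \ge\ t\left(\frac{\vol_2(\Omega_{-\e})}{C_*}-\e\int_\Omega\frac{dx}{t^{-1/2}+\dist(x,\partial\Omega)}\right).
\]
\end{thmnonumber}

To describe the proof, rescale so that $t=4$. If $-\Delta u=4u$, then the functions $u_n=\db^nu$ satisfy
\begin{equation}\label{eq:chain}
\db u_n=u_{n+1},\qquad\partial u_{n+1}=-u_n .
\end{equation}
The idea of relating this chain to the Weyl term is due to Tang and Wang \cite{TW}. In place of their monodromy we use \emph{frames}. These are vector-valued approximate solutions $U_0,U_1,\dots$ of \eqref{eq:chain} which are pairwise orthogonal on $\partial\Omega$. A matrix version of Szeg\H o's centre of mass argument \cite{Sz} yields a frame whose squared error is at most $\pi$ times the remainder term. It then remains to bound this error from below. The function $\langle U_0,U_1\rangle$ vanishes on $\partial\Omega$, while its $\db$-derivative there is $\pm1$ up to the error. It therefore nearly solves an overdetermined problem. A truncation argument from the theory of free boundaries \cite{Caf,Bu} shows that this is impossible if the boundary keeps gaining length below the wavelength.

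Since the error is non-negative, the construction also gives $R_D\ge0$ and $R_N\ge0$. No novelty is claimed for these signs. The first is the theorem of \cite{TW}, where a Neumann counterpart is listed as being in preparation.

\paragraph{Outline:}
Sec.~\ref{sec:prelim} contains the classical upper bounds, the reduction to simply connected domains and a lemma on matrix-valued inner functions. Frames are constructed in Sec.~\ref{sec:frames}, and their error is estimated in Sec.~\ref{sec:defect}. The main theorems are proved in Sec.~\ref{sec:bounds} and applied to snowflakes in Sec.~\ref{sec:snow}. Sec.~\ref{sec:constants} lists the constants.

\section{Preliminaries}\label{sec:prelim}
We identify $\mathbb R^2$ with $\C$ and write $\partial=\frac12(\partial_1-i\partial_2)$ and $\db=\frac12(\partial_1+i\partial_2)$. The Hermitian product $\langle\cdot,\cdot\rangle$ on $\C^m$ is linear in its first argument, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. The notation $f\ll g$ means $f\le Cg$ with an \emph{absolute} constant $C$, unless a subscript shows a dependence. We write $f\asymp g$ if $f/g$ lies between two positive constants, which may depend on $\Omega$.

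For $B\in\{D,N\}$ the Laplacian is defined by the form $\|\nabla u\|^2$ on $\mathcal V_D:=H^1_0(\Omega)$, resp.\ $\mathcal V_N:=H^1(\Omega)$. We let $N_B(\Omega,t)$ be the dimension of its spectral subspace for $[0,t]$, which may be infinite if $B=N$. Put $d(z):=\dist(z,\C\setminus\Omega)$. On a simply connected domain we have Ancona's Hardy inequality \cite{An}
\begin{equation}\label{eq:hardy}
\|v/d\|^2\le16\|\nabla v\|^2\qquad\text{for }v\in H^1_0(\Omega).
\end{equation}

\subsection{Minkowski content}\label{sec:mink}
Set
\[
V(\e):=\vol_2(\Omega_{-\e}),\qquad
J(\e):=\int_\Omega\frac{dx}{\e+d(x)}=\int_0^\infty\frac{V(x)}{(\e+x)^2}\,dx .
\]
The \emph{lower} and \emph{upper inner $\delta$-Minkowski contents} $\Ml$ and $\Mup$ are the lower and upper limits of $\e^{\delta-2}V(\e)$ as $\e\searrow0$. For all $\e,\rho>0$ we have
\begin{equation}\label{eq:VJ}
\frac{V(\rho)}{\e+\rho}\le J(\e)\le\frac{V(\rho)}{\e}+\int_\rho^\infty\frac{V(x)}{x^2}\,dx .
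\end{equation}
If $\delta\in(1,2)$ and $\Mup<\infty$, then $x^{\delta-2}V(x)$ is bounded, and Fatou's lemma gives
\begin{equation}\label{eq:Jlim}
\limsup_{\e\searrow0}\e^{\delta-1}J(\e)\le I_\delta\Mup,\qquad I_\delta:=\int_0^\infty\frac{x^{2-\delta}}{(1+x)^2}\,dx .
\end{equation}

\subsection{Upper bounds by Whitney covers}
A bounded quasidisk $\Omega$ is a uniform domain \cite{GH}. Hence, by \cite{BS}, there is $L\ge1$ such that every disk $\mathcal B$ with centre in $\overline\Omega$ and radius $\rho\le\diam\Omega$ satisfies
\begin{equation}\label{eq:quasi}
\vol_2(\mathcal B\cap\Omega)\ge\rho^2/L,\qquad
\int_{\mathcal B\cap\Omega}|u|^2\le L\rho^2\int_{L\mathcal B\cap\Omega}|\nabla u|^2 ,
\end{equation}
the latter for all $u\in H^1(\Omega)$ with mean zero on $\mathcal B\cap\Omega$. The next proposition is the standard bracketing estimate (cf.\ \cite{La91,NS,KS}) in the form we need.

\begin{prop}\label{prop:upper}
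There is an absolute constant $C^*$ such that $R_D(\Omega,t)\le C^*\sqrt t\,J(t^{-1/2})$ for all bounded open $\Omega$ and all $t>0$. If $\Omega$ is a quasidisk, then $R_N(\Omega,t)\ll_\Omega\sqrt t\,J(t^{-1/2})$ for all large $t$.
\end{prop}
\begin{proof}
Let $\e=t^{-1/2}$. Take a Whitney decomposition of $\Omega$ into squares with $\diam Q\le\dist(Q,\partial\Omega)\le4\diam Q$, and let $\mathcal W$ consist of those with $\diam Q\ge\e$. The other squares lie in $\Omega_{-5\e}$. We have $\sum_{Q\in\mathcal W}\diam Q\le12J(\e)$ and $tV(6\e)\le7\sqrt t\,J(\e)$. Counting lattice points gives $|R_B(Q,t)|\ll\sqrt t\diam Q$ for $Q\in\mathcal W$. The first claim now follows from $N_D(\Omega,t)\ge\sum_{Q\in\mathcal W}N_D(Q,t)$.

For the second claim, cover $\Omega_{-5\e}$ by the disks $\mathcal B_i$ of radius $\eta\e$ around a maximal $\eta\e$-separated subset. Fix $\eta=\eta(L)$ small. By \eqref{eq:quasi} there are $\ll_\Omega tV(6\e)$ disks, and
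\[
t\int_{\Omega_{-5\e}}|u|^2\le\frac14\int_{\Omega_{-6\e}}|\nabla u|^2
\]
if $u$ has mean zero on each $\mathcal B_i\cap\Omega$. On each $Q\in\mathcal W$ we also require $u$ to be orthogonal to the Neumann eigenfunctions of $Q$ with eigenvalue $\le t$. If $Q$ meets $\Omega_{-6\e}$ we use $2t$ instead of $t$, which adds $\mathcal O(1)$ conditions because $\diam Q\le6\e$. Altogether these are at most $\vol_2(\Omega)t/4\pi+\mathcal O_\Omega(\sqrt t\,J(\e))$ linear conditions, and they imply $t\|u\|^2<\|\nabla u\|^2$ for $u\ne0$.
\end{proof}

\subsection{Cutting along lines}
The following lemma uses the semigroup method of \cite{HKNSV}.

\begin{lem}\label{lem:cut}
Let $\Omega$ be bounded and open, let $\Sigma$ be a finite union of lines and let $\Omega':=\Omega\setminus\Sigma$. Then, as $t\to\infty$,
\[
N_D(\Omega',t)\le N_D(\Omega,t)\le N_D(\Omega',t+1)+\mathcal O(\sqrt t\log^2t).
\]
\end{lem}
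\begin{proof}
The first inequality is domain monotonicity. For an open set $O$, let $T_O$ be its Dirichlet heat operator at time $1/t$, extended by zero to $L^2(\mathbb R^2)$. Put $w:=t^{-1/2}\log t$. Brownian motion moves a distance $w$ before time $1/t$ with probability $p=\mathcal O(t^{-4})$. If $O$ and $O'$ coincide in the $w$-neighbourhood of a set $A$, the Feynman--Kac formula and the Cauchy--Schwarz inequality give $|(T_O-T_{O'})f|^2\le p\,e^{\Delta/t}|f|^2$ on $A$. Thus $1_A(T_O-T_{O'})$ has norm $\mathcal O(t^{-2})$. Let $\Sigma_w$ be the $w$-neighbourhood of $\Sigma$. Taking $A=\C\setminus\Sigma_w$ and $A=\Sigma_w$ we find
\[
T_\Omega-T_{\Omega'}=1_{\Sigma_w}\big(T_{\Omega\cap\Sigma_{2w}}-T_{\Omega'\cap\Sigma_{2w}}\big)+\mathcal O(t^{-2}).
\]
Apply the bound $N_D(O,\tau)\le\vol_2(O)\tau/2\pi$ of \cite{LY} with $\tau=2t\log t$. It shows that the right-hand side is within $\mathcal O(t^{-2})$ of an operator of rank $\mathcal O(\sqrt t\log^2t)$. Since $e^{-1}-\mathcal O(t^{-2})\ge e^{-(t+1)/t}$ for large $t$, the min-max principle gives the claim.
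\end{proof}

\subsection{Matrix-valued inner functions}
Let $\D$ be the unit disk and $H^2$ the Hardy space of $\C^m$-valued functions on $\D$. We call $\Omega$ a \emph{smooth Jordan domain} if there is a conformal map $\phi\colon\D\to\Omega$ which extends to a diffeomorphism of the closures. Transported by $\phi$, the factorisation theorem \cite[Thm.~8.1.1]{PS} reads as follows.

\begin{lem}[\cite{PS}]\label{lem:fact}
Let $\Omega$ be a smooth Jordan domain and let $G\colon\partial\Omega\to GL_m(\C)$ be smooth. Then there is a smooth map $H\colon\overline\Omega\to GL_m(\C)$, holomorphic in $\Omega$, such that $GH$ is unitary on $\partial\Omega$.
\end{lem}

By complex conjugation, $H$ can also be chosen antiholomorphic instead.

Let $\beta_\alpha(w):=(w-\alpha)/(1-\bar\alpha w)$, and let $\mathbb P\cong\C P^{m-1}$ be the set of orthogonal projections of rank one on $\C^m$. For $x=(\alpha_j,P_j)_{j=1}^n$ in $\mathcal X_n:=(\D\times\mathbb P)^n$ consider the Blaschke--Potapov product
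\[
\Theta_x:=(I-P_1+\beta_{\alpha_1}P_1)\cdots(I-P_n+\beta_{\alpha_n}P_n),
\]
with $\Theta_x=I$ if $n=0$. It is unitary on the circle, and $\det\Theta_x=\prod_j\beta_{\alpha_j}$ has winding number $n$. For $m=1$ the next lemma goes back to Szeg\H o \cite{Sz} and to Fisher and Micchelli \cite{FM}.

\begin{lem}\label{lem:top}
Let $\mathcal S\subset H^2$ be a closed subspace of codimension at most $N$. Then there are $n\le N$ and $x\in\mathcal X_n$ such that all columns of $\Theta_x$ lie in $\mathcal S$.
\end{lem}
\begin{proof}
We may assume $N\ge1$. Write $\mathcal S=\ker F$ with $F\colon H^2\to\C^N$ bounded and linear. Applying $F$ to each column gives a map $x\mapsto F\Theta_x$ from $\mathcal X_N$ to $\C^{N\times m}$. Both are oriented manifolds of dimension $2mN$. Set $\beta_\alpha:=-\alpha$ for $|\alpha|=1$. By dominated convergence on the circle, the map then extends continuously to the compact set $\overline{\mathcal X_N}=(\overline\D\times\mathbb P)^N$. If $x\in\partial\mathcal X_N$, some factors are constant unitary matrices and can be moved to the right. Hence a zero on $\partial\mathcal X_N$ yields a zero on some $\mathcal X_n$ with $n<N$. It therefore suffices to find a zero on $\overline{\mathcal X_N}$. Suppose there is none, so that the map has degree $0$ at the origin.

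We compare with a model. Fix distinct $w_1,\dots,w_N\in\D$ and let $F_0h:=(h_1(w_i))_{i=1}^N$. Then $F_0\Theta_x=0$ means that the first row of $\Theta_x$ vanishes at every $w_i$. In that case $\det\Theta_x$ vanishes there too, so $(\alpha_j)$ is a permutation of $(w_i)$. At $\alpha_1$ all factors but the first are invertible, so $P_1$ projects onto the first coordinate axis. By induction so does every $P_j$. Hence there are exactly $N!$ zeros, all in $\mathcal X_N$. They lie in the chart in which $P_j$ projects onto the line through $(1,\bar v_j)$, with $v_j\in\C^{m-1}$. In this chart the first row of $\Theta_x$ is
\[
\Big(\prod_j\beta_{\alpha_j},\ \sum_j\beta_{\alpha_1}\cdots\beta_{\alpha_{j-1}}(\beta_{\alpha_j}-1)v_j\Big)+\mathcal O(|v|^2).
\]
At each zero the derivative of $x\mapsto F_0\Theta_x$ is therefore complex linear. After reordering the $w_i$, it is diagonal in $(\alpha_j)$ and triangular in $(v_j)$, with non-zero diagonal entries. All zeros thus count with the same sign, and the degree is $\pm N!$.

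For $\mathbf A=(A_1,\dots,A_N)\in(\C^{N\times m})^N$ consider the homotopy
\[
(\tau,x)\mapsto(1-\tau)F_0\Theta_x+\tau F\Theta_x+\sum_{i=1}^NA_i\Theta_x(w_i).
\]
If $x\in\mathcal X_n$ with $n<N$, one of the matrices $\Theta_x(w_i)$ is invertible, so this expression is a submersion in $\mathbf A$. By parametric transversality, for almost every $\mathbf A$ the origin is a regular value on $\mathbb R\times\mathcal X_n$ for all $n<N$. As $1+2mn<2mN$, it is then not attained. So the homotopy has no zero on $\partial\mathcal X_N$. Taking such an $\mathbf A$ small, we conclude that $\pm N!=0$, a contradiction.
\end{proof}

\section{Estimates of frames and of counting functions}
In Sec.~\ref{sec:frames} and Sec.~\ref{sec:defect}, $\Omega$ is a smooth Jordan domain and $t=4$, so that the Weyl term is $\vol_2(\Omega)/\pi$. For scalar or vector-valued functions put
\[
q(u,v):=\int_\Omega\big(\langle\nabla u,\nabla v\rangle-4\langle u,v\rangle\big),\qquad q(u):=q(u,u).
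\]

\subsection{Frames}\label{sec:frames}
We make the chain \eqref{eq:chain} finite by switching on a weak constant magnetic field, which turns it into a ladder of Landau levels. For an integer $M\ge\max\{2,\sup_\Omega|z|^2\}$ let
\[
\partial_M:=\partial-\frac{\bar z}{2M},\qquad\db_M:=\db+\frac z{2M},\qquad a_n:=\sqrt{1-n/M}.
\]
Then $[\partial_M,\db_M]=1/M$ and
\begin{equation}\label{eq:leibniz}
\db\langle U,U'\rangle=\langle\db_MU,U'\rangle+\langle U,\partial_MU'\rangle .
\end{equation}
Given $U_0,\dots,U_M\in C^\infty(\overline\Omega;\C^m)$, set $U_{M+1}:=0$ and define $X=(X_n)_{n=0}^M$ and $Y=(Y_n)_{n=0}^M$ by
\[
X_n:=\db_MU_n-a_nU_{n+1},\qquad Y_n:=\partial_MU_{n+1}+a_nU_n .
\]

\begin{defn}\label{def:frame}
Let $B\in\{D,N\}$. The family $(U_n)$ is a \emph{$B$-frame with defect at most $\En$} if the following hold.
\begin{enumerate}
\item\label{F1} On $\partial\Omega$ the $U_n$ are pairwise orthogonal and $|U_n|=1$ for $n\ge1$. Moreover, on $\partial\Omega$ we have $U_0=0$ if $B=D$, and $|U_0|^2=2$ if $B=N$.
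\item\label{F2} $\|X\|^2+\|Y\|^2\le\En$.
\item\label{F3} $|q(U_0,v)|^2\le32\,\En\|v\|_{H^1}^2$ for all $v\in\mathcal V_B^m$.
\end{enumerate}
\end{defn}

For $U\in C^\infty(\overline\Omega;\C^m)$, Stokes' theorem gives
\[
b(U):=\|\partial_MU\|^2-\|\db_MU\|^2-\frac{\|U\|^2}M
=\frac1{2i}\oint_{\partial\Omega}\Big(\langle dU,U\rangle+|U|^2\,\frac{z\,d\bar z-\bar z\,dz}{2M}\Big).
\]
Suppose that an $m\times m$ matrix function $\mathbf U$ is unitary on $\partial\Omega$, and let $\wind\mathbf U$ be the winding number of its determinant. Then $\oint\tr(d\mathbf U\,\mathbf U^*)=2\pi i\wind\mathbf U$, and so
\begin{equation}\label{eq:wind}
\sum_{U\text{ row of }\mathbf U}b(U)=\pi\wind\mathbf U-\frac mM\vol_2(\Omega).
\end{equation}

\begin{lem}\label{lem:identity}
If the $U_n$ are pairwise orthogonal on $\partial\Omega$, then
\[
\|Y\|^2-\|X\|^2=\|U_0\|^2-\|\db_MU_0\|^2+\sum_{n=1}^Mb(U_n).
\]
\end{lem}
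\begin{proof}
By \eqref{eq:leibniz},
\[
|Y_n|^2-|X_n|^2=|\partial_MU_{n+1}|^2-|\db_MU_n|^2+a_n^2\big(|U_n|^2-|U_{n+1}|^2\big)+2a_n\re\db\langle U_n,U_{n+1}\rangle .
\]
The last term integrates to zero. Now sum over $n$, using $a_0=1$ and $a_n^2-a_{n-1}^2=-1/M$.
\end{proof}

\begin{prop}[Existence of frames]\label{prop:exist}
Let $B\in\{D,N\}$ and suppose that $4$ is not an eigenvalue of the corresponding Laplacian. Then there is a $B$-frame with defect at most $\pi R_B(\Omega,4)$.
\end{prop}
\begin{proof}
Let $\mathcal L$ be the span of the eigenfunctions with eigenvalue below $4$, and let $\kappa:=\dim\mathcal L$. Put $\mathcal F:=\mathcal L$ if $B=D$, and $\mathcal F:=H^1(\Omega)\cap\mathcal L^\perp$ if $B=N$. On $\mathcal F$ the form $q$ is negative, resp.\ positive, and $|q(u)|\ge\gamma\|u\|^2_{H^1}$ for some $\gamma>0$. Expansion in eigenfunctions gives $|q(u,v)|^2\le4|q(u)|\,\|v\|^2_{H^1}$ for $u\in\mathcal F$ and $v\in\mathcal V_B$. It thus suffices to find $(U_n)$ which satisfies \ref{F1}, has $U_0\in\mathcal F^m$, and obeys
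\begin{equation}\label{eq:goal}
\|X\|^2+\|Y\|^2+\tfrac18|q(U_0)|\le\pi R_B(\Omega,4).
\end{equation}

\emph{Neumann conditions.} Let $m=M+1$. The form
\[
q_M(u):=\tfrac12\big(\|\partial_Mu\|^2+\|\db_Mu\|^2\big)-\big(1+\tfrac1{2M}\big)\|u\|^2
\]
equals $\frac14q(u)+\mathcal O_\Omega(1/M)\|u\|^2_{H^1}$. Fix $M$ so large that $q_M\ge\frac18q$ on $\mathcal F$.

For $\psi=(\psi_0,\dots,\psi_M)^{\mathsf T}$ let $(T\psi)_n:=a_n\psi_{n+1}$. The invertible matrix $e^{-|z|^2/2M}e^{\bar zT}$ solves $\db_MG=TG$, and so does its product with any holomorphic matrix on the right. Let $\Lambda:=\operatorname{diag}(2^{-1/2},1,\dots,1)$. By Lem.~\ref{lem:fact} there is a solution $G$, smooth and invertible on $\overline\Omega$, such that $\Lambda G$ is unitary on $\partial\Omega$. Invertibility on $\overline\Omega$ implies $\wind(\Lambda G)=0$.

The functions $h\in H^2$ for which the $0$-th entry of $G\cdot(h\circ\phi^{-1})$ is orthogonal to $\mathcal L$ form a closed subspace of codimension at most $\kappa$. Take $\Theta$ from Lem.~\ref{lem:top}, and let $U_0,\dots,U_M$ be the rows of $\mathbf U:=G\cdot(\Theta\circ\phi^{-1})$. Then \ref{F1} holds, $U_0\in\mathcal F^m$ and $X=0$. Applying \eqref{eq:wind} to $\Lambda\mathbf U$ gives
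\[
\tfrac12b(U_0)+\sum_{n=1}^Mb(U_n)\le\pi\kappa-\vol_2(\Omega).
\]
With Lem.~\ref{lem:identity} this becomes $\|Y\|^2+q_M(U_0)\le\pi\kappa-\vol_2(\Omega)$, which implies \eqref{eq:goal}.

\emph{Dirichlet conditions.} Let $m=M$. On $H^1_0(\Omega)$ we have $\|\db u\|^2=\frac14\|\nabla u\|^2$. So we can fix $M$ so large that
\begin{equation}\label{eq:Dform}
\|u\|^2-\|\db_Mu\|^2\ge\tfrac3{16}|q(u)|\qquad\text{for }u\in\mathcal L .
\end{equation}
For $\psi=(\psi_1,\dots,\psi_M)^{\mathsf T}$ let $(S\psi)_1:=0$ and $(S\psi)_{n+1}:=a_n\psi_n$, and let $\mathbf e$ be the first basis vector. The matrix $e^{|z|^2/2M}e^{-zS}$ solves $(\partial_M+S)G=0$. The antiholomorphic version of Lem.~\ref{lem:fact} gives a solution $G$ which is smooth and invertible on $\overline\Omega$ and unitary on $\partial\Omega$.

For $u\in\mathcal L$ choose $h_u\in C^\infty(\overline\Omega;\C^M)$, linearly in $u$, with $\partial h_u=-uG^{-1}\mathbf e$. Subtracting an antiholomorphic function, we may assume that $h_u\circ\phi$ agrees on the circle with a holomorphic function $p_u\in C^\infty(\overline\D;\C^M)$ with $p_u(0)=0$. Approximate $u\mapsto p_u$ in $C^1(\overline\D)$ by an \emph{injective} linear map $u\mapsto\tilde p_u$ into the polynomials that vanish at $0$ and have degree at most $K$, for some $K$. Put $\tilde h_u:=h_u+(\tilde p_u-p_u)\circ\phi^{-1}$. If the approximation is close enough, then for all $u\in\mathcal L$ and all antiholomorphic $g$ the function $\psi=G\cdot(\tilde h_u+g\circ\phi^{-1})$ satisfies
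\begin{equation}\label{eq:Ysmall}
\|(\partial_M+S)\psi+u\mathbf e\|^2=\big\|G\,\partial\big((\tilde p_u-p_u)\circ\phi^{-1}\big)\big\|^2\le\tfrac1{32}|q(u)| .
\end{equation}

On the circle, the functions $w^K\overline{\tilde p_u}$ form a $\kappa$-dimensional space of polynomials of degree less than $K$. Its sum with $w^KH^2$ has codimension $KM-\kappa$ in $H^2$. Let $\Theta$ be given by Lem.~\ref{lem:top} for this sum, and let $\overline\Theta$ be its entrywise conjugate. Then $w^K\overline\Theta$ is unitary on the circle, and its determinant has winding number at least $\kappa$. Its columns have the form $\tilde p_{u_j}+g_j$, where $u_j\in\mathcal L$ and $g_j$ is antiholomorphic near $\overline\D$.

Let $U_0:=(u_1,\dots,u_M)$, and let $U_1,\dots,U_M$ be the rows of the matrix with columns $G\cdot(\tilde h_{u_j}+g_j\circ\phi^{-1})$. Then \ref{F1} holds. By \eqref{eq:Ysmall} we have $\|Y\|^2\le\frac1{32}|q(U_0)|$, and by \eqref{eq:wind} we have $\sum_{n\ge1}b(U_n)\ge\pi\kappa-\vol_2(\Omega)$. Lem.~\ref{lem:identity} and \eqref{eq:Dform} now give
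\[
\|X\|^2+\|Y\|^2\le2\|Y\|^2-\tfrac3{16}|q(U_0)|+\vol_2(\Omega)-\pi\kappa\le\pi R_D(\Omega,4)-\tfrac18|q(U_0)| .\qedhere
\]
\end{proof}

\subsection{The defect of a frame and the inner parallel volume}\label{sec:defect}
A frame is normalised only on $\partial\Omega$ and may be very large inside. We first show that the set where it is large has small capacity.

\begin{lem}\label{lem:cap}
Let $A$ be a constant $\ell\times\ell$ matrix of operator norm at most $2$. Let $\Psi\in C^\infty(\overline\Omega;\C^\ell)$ satisfy $|\Psi|\le3$ on $\partial\Omega$, and put $E:=\db\Psi-A\Psi$. There are an absolute constant $C_0$ and a real function $\chi\in H^1_0(\Omega)$ such that
\[
\chi=1\ \text{ on }\ Z:=\{d\ge1\}\cup\{|\Psi|\ge C_0\},\qquad\|\nabla\chi\|^2\ll J(1)+\|E\|^2 .
\]
\end{lem}
\begin{proof}
For $z\in\overline\Omega$ and $y\in\C$ write $\rho:=|z-y|$ and $d_1(y):=1+d(y)$, and define
\[
\omega(z,y):=\frac{25\rho^2}{d_1(y)}+d_1(y),\qquad h(z,y):=e^{(\bar y-\bar z)A}\Psi(z).
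\]
Put $(f,g)_z:=\int_\C\langle f,g\rangle e^{-\omega}\,dy$, with norm $|\cdot|_z$, and $W(z):=1+|h|_z^2$.

We have $e^{-2\rho}|\Psi|\le|h|\le e^{2\rho}|\Psi|$ and $\omega\ge10\rho$. Since $d_1$ is $1$-Lipschitz, we also have $\omega\le d_1(z)+26$ for $\rho\le1$, and $\omega\ge d_1(z)+7\rho$ for $\rho\ge d_1(z)/2$. Therefore
\begin{equation}\label{eq:W}
e^{-d_1(z)}|\Psi(z)|^2\ll|h|^2_z\ll|\Psi(z)|^2,\qquad
\int_\C\frac{|h|^2e^{-\omega}}{d_1(y)}\,dy\ll\frac{W(z)}{d_1(z)} .
\end{equation}
For the last bound, note that $d_1(y)\ge d_1(z)/2$ where $\rho<d_1(z)/2$. The remaining region contributes at most $e^{-d_1(z)}|\Psi|^2\int_{\rho\ge d_1(z)/2}e^{-3\rho}dy\ll|h|_z^2/d_1(z)$.

All derivatives below are taken in $z$. They pass under the integral because the integrands decay exponentially in $\rho$. Let $h':=\partial h-(\partial\omega)h$ and $h'':=\db h=e^{(\bar y-\bar z)A}E$, so that $|h''|_z\ll|E|$. Set $\mu:=(h',h)_z/W$ and $\nu:=(h'',h)_z/W$. Then $\partial\log W=\mu+\bar\nu$ and $|\nu|\ll|E|$. From $\db h'=(\partial-\partial\omega)h''-25h/d_1(y)$ we compute
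\[
\db\mu-\partial\nu=\Big(\frac{|h'|_z^2}W-|\mu|^2\Big)-\Big(\frac{|h''|_z^2}W-|\nu|^2\Big)-\frac{25}W\int_\C\frac{|h|^2e^{-\omega}}{d_1(y)}\,dy .
\]
The first bracket is non-negative by the Cauchy--Schwarz inequality. Hence, with an absolute constant $C$,
\begin{equation}\label{eq:subh}
\tfrac14\Delta\log W=(\db\mu-\partial\nu)+2\re\partial\nu\ \ge\ 2\re\partial\nu-C|E|^2-\frac C{1+d}.
\end{equation}
By \eqref{eq:W} there is an absolute constant $C_1$ with $\log W\le C_1$ on $\partial\Omega$. Let $\chi_0:=\min\{(\log W-C_1)_+,1\}\in H^1_0(\Omega)$. Multiplying \eqref{eq:subh} by $\chi_0$ and integrating by parts gives
\[
\|\nabla\chi_0\|^2\ll\|E\|\,\|\nabla\chi_0\|+\|E\|^2+J(1).
\]
Again by \eqref{eq:W}, $\chi_0=1$ at all points where $d<1$ and $|\Psi|\ge C_0$, provided that $C_0$ is large enough. Since $V(1)\le2J(1)$, the function $\chi:=\max\{\chi_0,\min\{d,1\}\}$ has the required properties.
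\end{proof}

\begin{prop}\label{prop:defect}
If $\Omega$ carries a $D$-frame or an $N$-frame with defect at most $\En$, then
\[
V(r)\ll\En+rJ(1)\qquad\text{for all }r>0 .
\]
\end{prop}
\begin{proof}
For $r\ge1$ this follows from \eqref{eq:VJ}. Let $r<1$ and put $\mathcal K:=J(1)+\En$. It suffices to show that $V(r)\ll\En+r\mathcal K$.

\emph{Step 1: a cut-off.} The function $\Psi:=e^{|z|^2/2M}(2^{-n}U_n)_{n=0}^M$ satisfies the hypotheses of Lem.~\ref{lem:cap} with $(A\Psi)_n=2a_n\Psi_{n+1}$ and $|E|\le2|X|$. Let $Z$ be the set from that lemma. Then $\vol_2(\Omega\setminus Z)\le V(1)\ll\mathcal K$, and
\begin{equation}\label{eq:bounded}
|U_0|+|U_1|+|U_2|\ll1\qquad\text{on }\Omega\setminus Z .
\end{equation}
Let $\zeta$ minimise $\|\nabla\zeta\|$ among the real functions in $1+H^1_0(\Omega)$ that vanish a.e.\ on $Z$. Truncation shows that $0\le\zeta\le1$, and comparison with $1-\chi$ shows that $\|\nabla\zeta\|^2\ll\mathcal K$. By minimality,
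\begin{equation}\label{eq:EL}
\int_\Omega\nabla\zeta\cdot\nabla(\zeta v)=0\qquad\text{for all bounded }v\in H^1_0(\Omega).
\end{equation}
Both $\zeta$ and $\nabla\zeta$ vanish a.e.\ on $Z$, so \eqref{eq:bounded} may be used in every term that contains one of them.

The definitions of $X_1$ and $Y_0$ give $|\nabla U_1|\ll1+|X|+|Y|$ on $\Omega\setminus Z$. Testing \ref{F3} with $\zeta^2U_0$ gives $\|\zeta\nabla U_0\|^2\ll\mathcal K^{1/2}\|\zeta\nabla U_0\|+\mathcal K$. Hence
\begin{equation}\label{eq:cacc}
\|\zeta\nabla U_0\|^2+\|\zeta\nabla U_1\|^2\ll\mathcal K .
\end{equation}

\emph{Step 2: the overdetermined problem.} Put $s:=\langle U_0,U_1\rangle$ and $g:=|U_1|^2-|U_0|^2$. By \ref{F1}, on $\partial\Omega$ we have $s=0$ and $g=\sigma$, where $\sigma=1$ if $B=D$ and $\sigma=-1$ if $B=N$. By \eqref{eq:leibniz},
\begin{equation}\label{eq:dbs}
\db s=g+\eta,\qquad\eta:=\langle X_0,U_1\rangle+\langle U_0,Y_0\rangle,\qquad\int_{\Omega\setminus Z}|\eta|^2\ll\En .
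\end{equation}
Moreover $|s|+|g|\ll1$ on $\Omega\setminus Z$, and $\|\zeta\nabla s\|^2+\|\zeta\nabla g\|^2\ll\mathcal K$ by \eqref{eq:cacc}.

Let $v\in H^1_0(\Omega)$ be bounded. The product rule and \eqref{eq:EL}, applied to $sv$, give
\[
\int\nabla(\zeta^2s)\cdot\nabla v=\int\nabla s\cdot\nabla(\zeta^2v)-4\int\zeta v\,\nabla\zeta\cdot\nabla s-2\int sv|\nabla\zeta|^2 .
\]
By \eqref{eq:dbs}, the first integral on the right equals
\[
4\int\db s\,\partial(\zeta^2v)=-4\int\zeta^2v\,\partial g+4\int\eta\,\big(2\zeta v\,\partial\zeta+\zeta^2\partial v\big).
\]
The Cauchy--Schwarz inequality and the bounds above now yield
\begin{equation}\label{eq:test}
\Big|\int\nabla(\zeta^2s)\cdot\nabla v\Big|\ll\mathcal K\,\|v\|_\infty+\En^{1/2}\|\nabla v\| .
\end{equation}

\emph{Step 3: truncation.} Let $f\in H^1_0(\Omega)$ be obtained from $\zeta^2s$ by truncating its real and imaginary parts to $[-r,r]$. Then $\re\int\nabla(\zeta^2s)\cdot\nabla\bar f=\|\nabla f\|^2$, so \eqref{eq:test} with $v=\bar f$ implies
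\begin{equation}\label{eq:trunc}
\|\nabla f\|^2\ll r\mathcal K+\En .
\end{equation}
We split $\Omega_{-r}$ into three parts.

The part where $|f|\ge r$ has area at most $\|f/d\|^2$, which is $\ll r\mathcal K+\En$ by \eqref{eq:hardy} and \eqref{eq:trunc}.

Next, $\zeta^2g-\sigma$ lies in $H^1_0(\Omega)$ and $\|\nabla(\zeta^2g)\|^2\ll\mathcal K$. By \eqref{eq:hardy}, the part where $|\zeta^2g|<\frac12$ has area at most $4r^2\|(\zeta^2g-\sigma)/d\|^2\ll r^2\mathcal K$.

Almost everywhere on the remaining part we have $f=\zeta^2s$, $\nabla f=\nabla(\zeta^2s)$ and $\zeta\gg1$, and hence $|s|\ll r$. There \eqref{eq:dbs} gives
\[
\tfrac12\le|\zeta^2g|=|\db f-2\zeta s\,\db\zeta-\zeta^2\eta|\ll|\nabla f|+r|\nabla\zeta|+\zeta|\eta| .
\]
Squaring and integrating shows that this part also has area $\ll r\mathcal K+\En$.
\end{proof}

\subsection{Bounds on eigenvalue counting functions}\label{sec:bounds}
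Neumann eigenvalues are unstable under general approximations of a domain. For conformal exhaustions, however, they are semicontinuous in the direction we need.

\begin{lem}\label{lem:exhaust}
Let $\phi$ map $\D$ conformally onto a bounded domain $\Omega$, and let $\Omega^\rho:=\phi(\rho\D)$. If $0<t'<t<t''$, then for all $\rho<1$ close enough to $1$
\[
N_D(\Omega^\rho,t'')\ge N_D(\Omega,t),\qquad N_N(\Omega^\rho,t')\le N_N(\Omega,t).
\]
\end{lem}
\begin{proof}
The first inequality follows from the density of $C_c^\infty(\Omega)$ in $H^1_0(\Omega)$. For the second we may assume that $\kappa:=N_N(\Omega,t)$ is finite. Let $\Pi$ be the spectral projection for $[0,t]$. For $v\in C^\infty(\overline\D)$, conformal invariance of the Dirichlet integral gives
\begin{equation}\label{eq:pull}
t\int_\D|v|^2|\phi'|^2\le\int_\D|\nabla v|^2+k(v),\qquad k(v):=t\,\|\Pi(v\circ\phi^{-1})\|^2 .
\end{equation}
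Since $0$ is an isolated eigenvalue, $\Omega$ supports a Poincar\'e inequality. So $k$ extends to a bounded form on $H^1(\D)$ of rank at most $\kappa$.

Apply \eqref{eq:pull} to the rotations $v(e^{-i\theta}\,\cdot)$ and average against the Poisson kernel $P_\rho(\theta)\,d\theta/2\pi$. Put $\phi_\rho(w):=\phi(\rho w)$. By subharmonicity, the average of $|\phi'(e^{i\theta}w)|^2$ is at least $|\phi'(\rho w)|^2\ge|\phi_\rho'(w)|^2$. Rotations act strongly continuously on $H^1(\D)$ and $k$ has finite rank, so the averaged form tends to $k$ in norm as $\rho\nearrow1$. Hence
\[
t\int_\D|v|^2|\phi_\rho'|^2\le\int_\D|\nabla v|^2+k(v)+o(1)\|v\|^2_{H^1(\D)}
\]
for smooth $v$, and by density for all $v\in H^1(\D)$. Also $\|v\|^2_{H^1(\D)}\ll_\phi\int_\D(|\nabla v|^2+|v|^2|\phi_\rho'|^2)$ uniformly for $\rho\ge\frac12$. On the kernel of $k$, which has codimension at most $\kappa$, the Rayleigh quotient of $\Omega^\rho$ is therefore at least $t-o(1)$.
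\end{proof}

\begin{thm}\label{thm:main}
There is an absolute constant $C_*$ with the following property. Let $\Omega\subset\mathbb R^2$ be a bounded open set whose components are simply connected. Then for $B\in\{D,N\}$ and all $t,\e>0$
\begin{equation}\label{eq:main}
V(\e)\le C_*\left(\frac{R_B(\Omega,t)}t+\e J(t^{-1/2})\right).
\end{equation}
\end{thm}
\begin{proof}
First let $\Omega$ be a smooth Jordan domain and suppose that $t$ is not an eigenvalue. Apply Prop.~\ref{prop:exist} and Prop.~\ref{prop:defect} to the dilate $\frac12\sqrt t\,\Omega$, with $r=\frac12\sqrt t\,\e$. This gives $R_B(\Omega,t)\ge0$ and
\[
tV(\e)\ll R_B(\Omega,t)+t\e J(2t^{-1/2}).
\]
Since $J$ is decreasing, \eqref{eq:main} follows. It extends to all $t$ by right-continuity.

Now let $\Omega$ be bounded and simply connected. The sets $\Omega^\rho$ are smooth Jordan domains, and $\dist(\cdot,\C\setminus\Omega^\rho)$ increases to $d$ as $\rho\nearrow1$. By dominated convergence, the area of $\Omega^\rho$ and its functions $V$ and $J$ converge to those of $\Omega$. Apply \eqref{eq:main} to $\Omega^\rho$ at the energy $t''$ if $B=D$, and at $t'$ if $B=N$. Use Lem.~\ref{lem:exhaust}, let $\rho\nearrow1$, and then let $t',t''\to t$.

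Finally, all terms in \eqref{eq:main} are additive over the components of an open set.
\end{proof}

\begin{thm}[Weak Weyl--Berry conjecture]\label{thm:wb}
Let $\delta\in(1,2)$ and let $\Omega\subset\mathbb R^2$ be a bounded domain. Write $\underline R_B$ and $\overline R_B$ for the lower and upper limits of $t^{-\delta/2}R_B(\Omega,t)$ as $t\to\infty$, and consider the conditions
\[
\textup{(M)}\quad0<\Ml\le\Mup<\infty,\qquad\qquad\textup{(R$_B$)}\quad0<\underline R_B\le\overline R_B<\infty .
\]
\begin{enumerate}
\item If $\Omega$ is finitely connected, then \textup{(M)} is equivalent to \textup{(R$_D$)}. When they hold,
\begin{equation}\label{eq:quant}
c_\delta\,\Ml\big(\Ml/\Mup\big)^{\frac{2-\delta}{\delta-1}}\le\underline R_D\le\overline R_D\le C_\delta\,\Mup,
\end{equation}
where $c_\delta,C_\delta>0$ depend only on $\delta$ and are given in Sec.~\ref{sec:constants}.
\item If $\Omega$ is simply connected and \textup{(M)} holds, then $\underline R_N$ obeys the same lower bound as $\underline R_D$.
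\item If $\Omega$ is a quasidisk, then \textup{(M)} is equivalent to \textup{(R$_N$)}.
\end{enumerate}
\end{thm}
\begin{proof}
In (i), let $\Sigma$ consist of one line through each bounded component of $\C\setminus\Omega$. The complement of $\Omega\setminus\Sigma$ is connected, so the components of $\Omega\setminus\Sigma$ are simply connected. Removing $\Sigma$ changes $V(\e)$ by $\mathcal O(\e)$ and hence preserves $\Ml$ and $\Mup$. By Lem.~\ref{lem:cut} it also preserves $\underline R_D$ and $\overline R_D$. We may therefore assume in all three parts that \eqref{eq:main} holds.

Suppose that (M) holds. Take $\e=\eta t^{-1/2}$ in \eqref{eq:main} with $\eta>0$ fixed. By \eqref{eq:Jlim},
\[
\eta^{2-\delta}\Ml\le C_*\big(\underline R_B+\eta I_\delta\Mup\big).
\]
The choice $\eta^{\delta-1}=\Ml/(2C_*I_\delta\Mup)$ gives the lower bounds in (i) and (ii). The upper bounds in (i) and (iii) follow from Prop.~\ref{prop:upper} and \eqref{eq:Jlim}.

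Conversely, suppose that (R$_B$) holds in the setting of (i) or (iii), so that $R_B(\Omega,t)\le At^{\delta/2}$ for $t\ge t_0$. For $\e_0>0$ let $S:=\sup_{\e\ge\e_0}\e^{\delta-2}V(\e)$, which is finite. If $\e\ge\e_0$ and $\Lambda\ge1$, then \eqref{eq:VJ} gives $J(\Lambda\e)\le\frac\delta{\delta-1}S(\Lambda\e)^{1-\delta}$. Fix $\Lambda$ with $C_*\frac\delta{\delta-1}\Lambda^{1-\delta}\le\frac12$. Then \eqref{eq:main} with $t=(\Lambda\e)^{-2}$ yields
\[
\e^{\delta-2}V(\e)\le C_*A\Lambda^{2-\delta}+\tfrac12S\qquad\text{for }\e_0\le\e\le\Lambda^{-1}t_0^{-1/2}.
\]
For larger $\e$ the left-hand side is at most $\vol_2(\Omega)(\Lambda\sqrt{t_0})^{2-\delta}$. Hence $S$ is bounded independently of $\e_0$, and $\Mup<\infty$.

Since $\underline R_B>0$, Prop.~\ref{prop:upper} provides $c>0$ with $J(\e)\ge c\,\e^{1-\delta}$ for all small $\e$. By \eqref{eq:VJ} and the bound just proved, there is $C$ such that for every $\Lambda\ge1$
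\[
c\,\e^{1-\delta}\le V(\Lambda\e)/\e+C(\Lambda\e)^{1-\delta}.
\]
Choosing $\Lambda$ with $C\Lambda^{1-\delta}\le c/2$ shows that $\Ml>0$.
\end{proof}

The parallel volume need not follow a power law, and the energy need not be large.

\begin{cor}\label{cor:gauge}
Let $\Omega$ be as in Thm.~\ref{thm:main}. Suppose there are $A\ge1$ and $\theta\in(0,1)$ with $V(\Lambda\e)\le A\Lambda^\theta V(\e)$ for all $\Lambda\ge1$ and $\e>0$. Then for all $t>0$
\[
tV(t^{-1/2})\ll_{A,\theta}R_D(\Omega,t)\ll_{A,\theta}tV(t^{-1/2})\qquad\text{and}\qquad R_N(\Omega,t)\gg_{A,\theta}tV(t^{-1/2}).
\]
\end{cor}
\begin{proof}
By \eqref{eq:VJ} we have $\e J(\e)\ll_{A,\theta}V(\e)$, so the upper bound follows from Prop.~\ref{prop:upper}. For the lower bounds take $\e=\eta t^{-1/2}$ in \eqref{eq:main}, use $V(\e)\ge A^{-1}\eta^\theta V(t^{-1/2})$, and choose $\eta=\eta(A,\theta)$ small.
\end{proof}

\begin{rem}\label{rem:scope}\
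\begin{enumerate}
\item Finite connectivity cannot be dropped from Thm.~\ref{thm:wb}, by the examples in \cite{LP96}.
\item Any general proof of \eqref{eq:weak} has to yield P\'olya's inequality. Indeed, let $G$ be a smooth bounded domain, let $L\ge2$ be an integer and put $\rho=L^{-1/\delta}$. A bounded disjoint union $\Omega$ of $L^j$ copies of $\rho^jG$, for $j\ge0$, satisfies (M). We have $|R_D(G,t)|=\mathcal O(t)$ for small $t$ and $|R_D(G,t)|=\mathcal O(\sqrt t\log t)$ for large $t$. Hence, uniformly in $n\ge0$,
\[
L^{-n}R_D(\Omega,\rho^{-2n}t)=\sum_{j\ge-n}L^jR_D(G,\rho^{2j}t)\longrightarrow R_D(G,t)\qquad\text{as }L\to\infty .
\]
So \eqref{eq:weak} for these sprays forces $R_D(G,t)\ge0$ for all $t$.
\item The method is two-dimensional, and \eqref{eq:main} is designed for boundaries of infinite length. It does not give the lower bound of order $\sqrt t$ expected for $\delta=1$.
\end{enumerate}
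\end{rem}

\subsection{Application to snowflakes}\label{sec:snow}
For $p\in(\frac14,\frac12)$, the $p$-Koch curve is the self-similar curve generated by four segments of length $p$. The homogeneous Rohde snowflake $R(p)$ is bounded by four outward copies of this curve erected on the sides of a square, see \cite{Ro,KS}. The Koch snowflake is built in the same way on an equilateral triangle, with $p=\frac13$. Let $\lambda_j^B$ denote the $j$-th eigenvalue.

\begin{cor}\label{cor:snow}
Let $\Omega$ be the Koch snowflake or one of the domains $R(p)$, and let $\delta=\log4/\log(1/p)$. Then for all large $t$
\[
R_D(\Omega,t)\asymp R_N(\Omega,t)\asymp N_N(\Omega,t)-N_D(\Omega,t)\asymp t^{\delta/2},
\]
and for all large $j$
\[
\lambda_j^D-\frac{4\pi j}{\vol_2(\Omega)}\asymp j^{\delta/2},\qquad\frac{4\pi j}{\vol_2(\Omega)}-\lambda_j^N\asymp j^{\delta/2}.
\]
\end{cor}
\begin{proof}
These domains are quasidisks \cite{Ro,GH}. Their boundaries are finite unions of self-similar sets of dimension $\delta$ satisfying the open set condition. So a maximal $\e$-separated subset of $\partial\Omega$ has $\asymp\e^{-\delta}$ points. By \eqref{eq:quasi} this gives $V(\e)\asymp\e^{2-\delta}$ for small $\e$, and Thm.~\ref{thm:wb} applies. The eigenvalue estimates follow because $N_B(\Omega,t)<j\le N_B(\Omega,\lambda_j^B)$ for $t<\lambda_j^B$.
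\end{proof}

In particular, the explicit Neumann bounds of \cite{KS} for the Koch snowflake, and for $R(p)$ with $p<(\sqrt3-1)/2$, have the correct order at every large $t$.

\section{Constants}\label{sec:constants}
The absolute constants $C^*$ and $C_*$ come from Prop.~\ref{prop:upper} and Thm.~\ref{thm:main}. Both are effective, but we have not computed them. The constants in Thm.~\ref{thm:wb} are
\[
I_\delta=\frac{(2-\delta)\pi}{\sin\big((\delta-1)\pi\big)},\qquad
c_\delta=\frac1{2C_*}\,(2C_*I_\delta)^{-\frac{2-\delta}{\delta-1}},\qquad
C_\delta=C^*I_\delta .
\]

\end{document}
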